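# Integral Eichler–Shimura maps and $p$-adic periods for Hida families on Shimura varieties

Claude

*Autonomous unpublished manuscript*

## Introduction

In [Oh] Ohta proved that, on ordinary parts, the $p$-adic Eichler–Shimura maps of the modular curves $X_1(Np^r)$ match the étale lattice with the $q$-expansion lattice. In the limit over $r$ they describe the unramified quotient of Hida's big Galois module in terms of $\Lambda$-adic cusp forms. By [KLZ] this description specializes to Faltings' comparison map in every weight. Thus the $p$-adic periods of ordinary cusp forms are units and vary in families. One would like to know the same in higher dimension, where the Jacobians used by Ohta are not available. For Hilbert modular surfaces at a split prime, the comparison of the two lattices is a conjecture of Fornea and Jin [FJ, Conj. 1.4 and 7.7].

We prove Ohta's theorem for all Shimura varieties of PEL type A or C at an odd prime where the group is split. This covers Siegel varieties of every genus, and Hilbert, Hilbert–Siegel and unitary Shimura varieties at totally split primes. Let $\mathbb H$ be the $\Lambda$-adic ordinary étale cohomology in the middle degree, $\mathbb S$ the module of ordinary $\Lambda$-adic cusp forms, and $W=W(\overline{\mathbb F}_p)$. We construct a Hecke and Galois equivariant **surjection**
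$$\mathrm{ES}\colon\mathbb H\longrightarrow(\mathbb S\,\widehat\otimes\,W)^{\sigma=U_\mu}$$
which specializes to the Hodge–Tate projection onto holomorphic cusp forms in every cohomological weight and at every $p$-power level. No hypothesis on residual representations is needed. The precise statement is Theorem 3.4. Corollary 3.6 shows that the two lattices considered by Fornea and Jin are equal, for totally real fields of any degree.

Other integral results for modular curves are in [Ca] and [BSV]. In higher dimension, the integral comparison theorems of [MT] and [Di] require level prime to $p$ and weights that are small compared with $p$. The theories which do vary the weight, [AIS], [DRW], [Pa], [RC] and [BCGP], invert $p$. Grossi, Loeffler and Zerbes [GLZ] obtain a meromorphic interpolation for the coherent $H^1$ of Hilbert modular surfaces, a piece which we do not treat. Work on Eichler–Shimura maps by perfectoid methods has also been announced by Caraiani, Mantovan, Newton and Rodríguez Camargo in the Siegel case, and by Birkbeck and Williams in the Hilbert case. We have not seen written accounts of it.

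The main difficulty is surjectivity. On the ordinary locus, a cusp form is turned into a cohomology class by multiplying it with the Kummer classes of the Serre–Tate coordinates. We show that this class almost extends to the whole Shimura variety. For this we use the Bruhat stratification of the Hodge–Tate period domain, following [CGH], [CGJ] and [BP]. The method of [CGJ] works at unipotent level, which is not enough to control the individual members of a family. A lemma on solvable $p$-adic groups (Lemma 2.3) allows us to descend along the torus without losing a cohomological degree. Finally, the theorem of Bloch and Kato on nearby cycles identifies the image.

### Notations and conventions

Throughout, $p$ is odd. We put $C=\mathbb C_p$ and write $\mathcal O_C$ for its valuation ring and $\mathfrak m$ for the maximal ideal. The word "almost" refers to $\mathfrak m$. The Frobenius of $W\subset\mathcal O_C$ is $\sigma$, and $\chi$ is the cyclotomic character. We fix a generator $\zeta$ of $\mathbb Z_p(1)$ and use it to trivialize Tate twists when the Galois action is irrelevant.

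Étale cohomology of varieties is always geometric. For a group scheme $H$ over $\mathbb Z_p$ we put $H_0=H(\mathbb Z_p)$.

## 1. Shimura varieties and their ordinary parts

In this section we set up the two sides of the comparison. The material is standard.

### 1.1. The tower at $p$

**Situation 1.1.** We fix a PEL datum of type A or C [Ko] which is unramified at $p$, with self-dual $\mathbb Z_p$-lattice $V_p$. We assume that its group of similitudes $G$, which is connected reductive over $\mathbb Z_p$, is split. We also fix an embedding of the reflex field into $\mathbb Q_p$ and a sufficiently small tame level. The Shimura varieties have dimension $d\ge1$.

The Hodge cocharacter $\mu$ splits $V_p$ into weight spaces $V^1\oplus V^0$, where $V^1$ has the type of the Lie algebra of the universal abelian variety. Let $P$ and $Q$ be the stabilizers of $V^1$ and $V^0$, and let $L=P\cap Q$. The unipotent radical $N_P$ of $P$ is abelian of rank $d$. Choose a split maximal torus $T\subset L$ and a Borel subgroup $B=TN\subset P$. Let $\Phi_P$ be the set of roots in $N_P$. The preimages in $G_0$ of $B(\mathbb Z/p^r)$ and $N(\mathbb Z/p^r)$ are denoted by $K_0(p^r)$ and $K_1(p^r)$.

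For a compact subgroup $K\subset G(\mathbb Q_p)$ let $Y_K$ be the Shimura variety over $\mathbb Q_p$ of level $K$. It is a projective limit if $K$ is not open. At infinite level, a point is an abelian variety $A$ with PEL structure, up to isogeny, together with an isomorphism $\eta\colon V_p[1/p]\to V_pA$. The group $G(\mathbb Q_p)$ acts on the left by $\eta\mapsto\eta g^{-1}$. We denote a $K$-module and the associated local system on $Y_K$ by the same letter.

Let $T^+$ be the monoid of all $\nu(p)$, for $\nu$ a dominant cocharacter. An element $s\in T^+$ satisfies $sB_0s^{-1}\subset B_0$, so it defines a finite étale map
$$\phi_s\colon Y_{B_0}\xrightarrow{\ \sim\ }Y_{sB_0s^{-1}}\longrightarrow Y_{B_0}.$$
The Hecke operator $U_s$ is the trace along $\phi_s$. We fix $t\in\mu(p)T^+$ such that $p$ divides $\alpha(t)$ for all positive roots $\alpha$. We put $U=U_t$ and $U_\mu=U_{\mu(p)}$, so that $U_\mu$ divides $U$.

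### 1.2. Ordinary cohomology

Let $\Lambda=\mathbb Z_p[[T_0]]$ and $\Lambda_r=\mathbb Z_p[T(\mathbb Z/p^r)]$ for $r\ge1$. By a *finite module* we mean a $\Lambda$-module of finite cardinality. We let $B_0$ act on it through $T_0$, and $T^+$ trivially. For a finite module $M$ put
$$H^i(M)=H^i_c(Y_{B_0},M(d))=\varinjlim_rH^i_c(Y_{K_0(p^r)},M(d)).$$
This is a union of finite $U$-stable groups, so the projector $e=\lim U^{m!}$ is defined on it. We put $H(M)=eH^d(M)$.

We extend functors on finite modules to finitely generated $\Lambda$-modules by taking the limit over finite quotients. In particular we have $\mathbb H=H(\Lambda)$.

Let $V$ be a $G$-stable $\mathbb Z_p$-lattice in an irreducible algebraic representation with lowest weight $\lambda$. We let $s\in T^+$ act on $V$ as $\lambda(s)^{-1}s$. The projection $\mathrm{pr}\colon V\to\mathbb Z_p(\lambda)$ is $B_0$-equivariant.

**Proposition 1.2** (Hida). *If $M$ is a finite $\Lambda_r$-module, then $H(M)=eH^d_c(Y_{K_0(p^r)},M(d))$, which is a finite group. The map $\mathrm{pr}$ induces an isomorphism*
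$$eH^d_c(Y_{K_1(p^r)},V(d))\xrightarrow{\ \sim\ }H(\Lambda_r(\lambda)).$$

*Proof.* For $r'\ge r$ the operator $U$ at level $K_0(p^{r'+1})$ factors through level $K_0(p^{r'})$. This gives the first claim. The second follows from Shapiro's lemma, because the action of $t$ on the kernel of $\mathrm{pr}$ is divisible by $p$. ∎

### 1.3. The Igusa tower and $p$-adic cusp forms

The ordinary locus is open and dense in the special fibre of the smooth model of $Y_{G_0}$ [We]. Over its formal completion lies the Igusa tower $\mathfrak I$. It is a pro-étale $L_0$-torsor over $\mathbb Z_p$, which parametrizes structure preserving isomorphisms
$$V^1\otimes\mu_{p^\infty}\cong A[p^\infty]^{\mathrm{mult}},\qquad V^0\otimes\mathbb Q_p/\mathbb Z_p\cong A[p^\infty]^{\text{ét}}.$$
It extends to a torsor $\mathfrak I^{\mathrm{tor}}$ over the ordinary locus of a smooth toroidal compactification, with boundary $D$. For $K\subset P_0$ let $\mathfrak I_K$ be the quotient of $\mathfrak I$ by the image of $K$ in $L_0$.

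Let $Y^{\mathrm{can}}$ be the locus at infinite level over $C$ where $A$ has good ordinary reduction and $\eta(V^1)$ spans the Tate module of the multiplicative part. Using $\zeta$ we get an $N_{P,0}$-torsor $c\colon Y^{\mathrm{can}}\to\mathfrak I_C$. In particular, the generic fibre of $\mathfrak I_{B_0}$ over $C$ is a subspace of $Y_{B_0}$. Because of the choice of $\zeta$, an element $\tau\in G_{\mathbb Q_p}$ satisfies
$$c(\tau x)=\mu(\chi(\tau))^{-1}\cdot\tau c(x).\tag{1}$$

**Proposition 1.3.**

(a) *For $s\in T^+$ the map $\phi_s$ extends to finite flat morphisms $\mathfrak I_{B_0}\to\mathfrak I_{sB_0s^{-1}}\to\mathfrak I_{B_0}$. The traces along them preserve the $d$-forms which are regular on $\mathfrak I^{\mathrm{tor}}$. For $s=\mu(p)$ the map comes from the endomorphism $\phi\colon A\mapsto A/A[p]^{\mathrm{mult}}$ of $\mathfrak I$, which lifts the Frobenius.*

(b) *At every $\overline{\mathbb F}_p$-point the completed local ring of $\mathfrak I$ is $W[[q_\alpha-1:\alpha\in\Phi_P]]$. In these coordinates $\phi$ is $q_\alpha\mapsto q_\alpha^p$. The reduction of $c$ modulo $p$ is the generic fibre of a product of $\mu_p$-torsors on $\mathfrak I$, given in these coordinates by the $p$-th roots of the $q_\alpha$.*

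(c) *The forms $\bigwedge_\alpha d\log q_\alpha$ are the germs of a generator $\omega_{\mathrm{can}}$ of $\Omega^d(\log D)$ on $\mathfrak I^{\mathrm{tor}}$.*

*Proof.* For (a) see [Hi, Ch. 8]. Part (b) is Serre–Tate theory [Ka]. Part (c) follows from [Ka, Thm. 3.7.1] and the extension of the Kodaira–Spencer isomorphism to the boundary [La, Thm. 6.4.1.1]. ∎

**Definition 1.4.** For a finite module $M$ let $\Omega(M)$ be the group of $B_0$-invariant sections of $M\otimes\Omega^d$ on $\mathfrak I$. A section is *cuspidal* if it is regular on $\mathfrak I^{\mathrm{tor}}$. Let $S(M)$ be the group of cuspidal sections which are fixed by a power of $U$, and put
$$E(M)=\{f\in S(M)\otimes W:\ \sigma f=U_\mu f\}.$$
We let $\tau\in G_{\mathbb Q_p}$ act on $E(M)$ as $[\mu(\chi(\tau))]\otimes\tau$. Finally we put $\mathbb S=S(\Lambda)$ and $\mathbb E=E(\Lambda)$.

The functors $S$ and $E$ are left exact, and $U_\mu$ is bijective on $S(M)$. After division by $\omega_{\mathrm{can}}$, which shifts the weight by $\delta=\sum_{\alpha\in\Phi_P}\alpha$, the module $\mathbb S$ is Hida's module of ordinary $\Lambda$-adic cusp forms.

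## 2. Restriction to the canonical locus

### 2.1. The Hodge–Tate period map

Let $j\colon Y_K\to X_K$ be the compactification used in [S3, Ch. IV] and [CGJ, §3.2], which is the closure in a minimally compactified Siegel variety. We view it as an adic space over $C$ if $K$ is open, and take the limit of diamonds otherwise. Let $X_\infty$ be the space at infinite level. Let $\mathcal F$ be the adic flag variety $G/P$ over $C$, with base point $o$.

For $0<\varepsilon<1/2$ let $X(\varepsilon)\subset X_\infty$ be the anticanonical locus. This is the quasi-compact open subset where the Hasse invariant has valuation at most $\varepsilon$ and the canonical subgroup is transversal to $\eta(V^0)$.

**Theorem 2.1** (Scholze, Caraiani–Gulotta–Johansson).

(a) *The space $X_\infty$ is perfectoid, and the Hodge–Tate filtration defines a $G(\mathbb Q_p)$-equivariant map $\pi\colon X_\infty\to\mathcal F$. A rank one point has ordinary semi-abelian reduction if and only if its image is $\mathbb Q_p$-rational. In that case the filtration is given by the Tate module of the multiplicative part.*

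(b) *For every closed subgroup $K\subset Q_0$ the image of $X(\varepsilon)$ in $X_K$ is affinoid perfectoid, with strongly Zariski closed boundary. Its ring of functions is $\mathcal O(X(\varepsilon))^K$.*

(c) *For a finite $\mathbb F_p[K]$-module $M$ put $\mathcal J_M=j_!(M\otimes\mathcal O^+/p)$. Then $H^i_c(Y_K,M)\otimes\mathcal O_C\to H^i_{\text{ét}}(X_K,\mathcal J_M)$ is an almost isomorphism.*

*Proof.* For (a) see [S3, §III.3 and Thm. IV.1.1] and [CGJ, §3]. For (b) see [CGJ, §3.2], which builds on [S3, §III.2] and [CGH, §4.1]. Part (c) is [S2, Thm. 3.13], followed by a passage to the limit. ∎

If $\mathcal U\subset\mathcal F$ is quasi-compact, open and $K$-stable, we write $H^i(\mathcal U,K,M)$ for the cohomology of $\mathcal J_M$ on the image of $\pi^{-1}(\mathcal U)$ in $X_K$. The transition maps of the tower are finite, and they are étale outside the boundary, where $\mathcal J_M$ vanishes. Hence there is a Hochschild–Serre spectral sequence
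$$H^a\big(K,M\otimes H^b(\mathcal U,\{1\},\mathbb F_p)\big)\Longrightarrow H^{a+b}(\mathcal U,K,M).\tag{2}$$

Let $w\in G_0$ represent an element of the Weyl group. The open subscheme $O_w=wQP/P$ of $G/P$ is an affine space with coordinates $x_\alpha$, indexed by $\alpha\in-w\Phi_P$. Let $\ell(w)$ be the number of positive roots in $-w\Phi_P$. Then exactly $d-\ell(w)$ positive roots do not occur in $wQw^{-1}$. For a subset $I\subset-w\Phi_P$ put
$$\mathbb D_{w,I}=\{\,|x_\alpha|\le1\text{ for all }\alpha,\quad|x_\alpha|=1\text{ for }\alpha\in I\,\}\subset\mathcal F.$$

**Lemma 2.2.** *Let $K\subset wQ_0w^{-1}$ be a closed subgroup which stabilizes $\mathbb D_{w,I}$. Then $H^i(\mathbb D_{w,I},K,\mathbb F_p)$ is almost zero for $i>0$.*

*Proof.* We may assume $w=1$. By Theorem 2.1 (a), $\pi$ maps the intersection of all $X(\varepsilon)$ into $O_1(\mathbb Z_p)$. The constructible topology is compact, so for small $\varepsilon$ it maps $X(\varepsilon)$ into the analytification of $O_1$. We fix such an $\varepsilon$. The $x_\alpha$ are then functions on $X(\varepsilon)$.

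The set $X(\varepsilon)$ contains $\pi^{-1}(o)$, and the polydiscs $\mu(p)^{-a}\mathbb D_{1,\varnothing}$ shrink to $o$. So the preimage of one of them lies in $X(\varepsilon)$. Since $\mu(p)^{-a}K\mu(p)^a\subset Q_0$, we may translate the whole situation by $\mu(p)^{-a}$. We then have to consider a $K$-stable subset of $X(\varepsilon)$ of the form
$$\{\,|f_\alpha|\le1\text{ for all }\alpha,\quad|g|=1\,\},\qquad g=\prod_{\alpha\in I}f_\alpha .$$

Functions with finite $K$-orbit are dense, by Theorem 2.1 (b) for the open subgroups of $K$. So we may assume that the $f_\alpha$ have finite orbits. As the subset is $K$-stable, it is also defined by the following two conditions:

- the elementary symmetric functions of the orbit of each $f_\alpha$ have absolute value at most $1$;
- the product of the orbit of $g$ has absolute value $1$.

These functions are $K$-invariant. Hence the image of the subset in $X_K$ is a rational subset $\operatorname{Spa}(R,R^+)$ of an affinoid perfectoid space, with strongly Zariski closed boundary $\operatorname{Spa}(R',R'^+)$. The sheaf $\mathcal O^+/p$ is almost acyclic on both spaces, and $R^+\to R'^+$ is almost surjective. The claim follows. ∎

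### 2.2. A lemma on solvable groups

Let $T_1\subset T_0$ be the maximal pro-$p$ subgroup. Fix $m\ge1$ and $w$, and put $N'=t^mN_0t^{-m}$ and $N^{(0)}=N'\cap wQ_0w^{-1}$. The count of root groups in the next proof is that of [CGJ]. The new point is that the torus contributes nothing, although $T_1N^{(0)}$ is in general not subnormal in $T_1N'$.

**Lemma 2.3.** *Let $A$ be a discrete $\mathbb F_p[T_1N']$-module. Assume that $H^i(T'N^{(0)},A)=0$ for all $i>0$ and all closed subgroups $T'\subset T_1$. Then $H^i(T_1N',A)=0$ for $i>d-\ell(w)$.*

*Proof.* Let $\alpha_1,\dots,\alpha_{d-\ell(w)}$ be the positive roots which do not occur in $wQw^{-1}$, ordered by non-increasing height. Let $N^{(k)}$ be generated by $N^{(0)}$ and the root subgroups of $N'$ for $\alpha_1,\dots,\alpha_k$. Commutators with the root group of $\alpha_k$ only involve roots of larger height. Therefore $N^{(k-1)}$ is normal in $N^{(k)}$, and the quotient is the root group $\mathcal N\cong\mathbb Z_p$ of $\alpha_k$.

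We show by induction on $k$ that $H^i(T'N^{(k)},A)=0$ for all $i>k$ and all closed $T'\subset T_1$. The case $k=0$ is the hypothesis. For $k\ge1$ let $T''$ be the kernel of $\alpha_k$ on $T'$, and let
$$\Gamma=\alpha_k(T')\subset1+p\mathbb Z_p .$$
This group is trivial or isomorphic to $\mathbb Z_p$. The subgroup $J=T''N^{(k-1)}$ is normal in $T'N^{(k)}$, with quotient $\Gamma\ltimes\mathcal N$.

By induction $H^b(J,A)=0$ for $b\ge k$. Put $A'=H^{k-1}(J,A)$. Both $\Gamma$ and $\mathcal N$ have cohomological dimension at most $1$. Hence $H^i(T'N^{(k)},A)$ vanishes for $i>k+1$, and
$$H^{k+1}(T'N^{(k)},A)=H^1\big(\Gamma,H^1(\mathcal N,A')\big).$$
In the same way $H^1(\Gamma,A')=H^k(T'N^{(k-1)},A)$, and this is zero by the induction hypothesis for $T'$.

The $\Gamma$-module $H^1(\mathcal N,A')$ is the module of coinvariants $A'_{\mathcal N}$, twisted by $\alpha_k^{-1}$. The twist is trivial because $A'$ is killed by $p$. So $H^1(\mathcal N,A')$ is a quotient of $A'$. Since $H^1(\Gamma,-)$ is right exact, the displayed group vanishes. ∎

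**Corollary 2.4.** *Let $M$ be a finite module killed by $p$ and let $m\ge1$. Then $H^i(\mathbb D_{w,I},t^mB_0t^{-m},M)$ is almost zero for $i>d-\ell(w)$.*

*Proof.* The group $t^mB_0t^{-m}=T_0N'$ acts on the special fibre of $G/P$ through $T(\mathbb F_p)$, so it stabilizes $\mathbb D_{w,I}$. We may pass to its pro-$p$ Sylow subgroup $T_1N'$ and then assume $M=\mathbb F_p$. By Lemma 2.2 and (2), the module $A=\mathfrak m\otimes H^0(\mathbb D_{w,I},\{1\},\mathbb F_p)$ satisfies the hypothesis of Lemma 2.3, and its $T_1N'$-cohomology is almost isomorphic to the groups in question. ∎

### 2.3. Extending classes from the canonical locus

Let $Z\subset\pi^{-1}(o)$ be the locus where the Hasse invariant has absolute value $1$. It contains $Y^{\mathrm{can}}$, and also points of bad reduction and boundary points. For $K\subset P_0$ let $Z_K$ be its image in $X_K$.

**Theorem 2.5.** *Let $M$ be a finite module.*

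(a) *We have $H^{d+1}(M)=0$. Hence the functor $H$ is right exact.*

(b) *If $pM=0$, then the restriction $H^d(M)\otimes\mathcal O_C\to H^d_{\text{ét}}(Z_{B_0},\mathcal J_M)$ is almost surjective.*

*Proof.* For (a) we may also assume $pM=0$. Fix $m\ge1$. If $O$ is a $T$-stable open subset of the special fibre of $G/P$, let $h^i(O)$ be the almost module $H^i(\,]O[\,,t^mB_0t^{-m},M)$, where $]O[$ is the preimage of $O$ under specialization.

Let $C_w$ be the orbit of $wP/P$ in the special fibre under the opposite Borel subgroup. It is the closed subspace of $O_w$ where the $\ell(w)$ coordinates $x_\alpha$ with $\alpha>0$ vanish. Thus $O_w\smallsetminus C_w$ is covered by $\ell(w)$ principal open subsets, and the preimages of their intersections are of the form $\mathbb D_{w,I}$. Corollary 2.4 and the Čech spectral sequence give
$$h^i(O_w)=0\quad(i>d),\qquad h^i(O_w\smallsetminus C_w)=0\quad(i\ge d).\tag{3}$$

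Enumerate the orbits as $C_{w_0},C_{w_1},\dots$ by increasing codimension, so that $C_{w_0}=O_1$. Let $\Theta_k$ be the union of the first $k+1$ orbits, which is open. The torus contracts $O_w$ to the point $wP/P$. So any orbit meeting $O_w$ contains $C_w$ in its closure. It follows that
$$\Theta_k=\Theta_{k-1}\cup O_{w_k},\qquad\Theta_{k-1}\cap O_{w_k}=O_{w_k}\smallsetminus C_{w_k}.$$
By (3) and the Mayer–Vietoris sequence, $h^d(\Theta_k)\to h^d(\Theta_{k-1})$ is surjective and $h^{d+1}(\Theta_k)=0$ for all $k$.

We now translate by $t^{-m}$ and apply Theorem 2.1 (c). This proves (a), and it shows that
$$H^d(M)\otimes\mathcal O_C\longrightarrow H^d(t^{-m}\mathbb D_{1,\varnothing},B_0,M)$$
is almost surjective for every $m\ge1$. The polydiscs $t^{-m}\mathbb D_{1,\varnothing}$ shrink to $o$. By [S4, Prop. 14.9], the colimit of the right hand sides is the cohomology of $\pi^{-1}(o)/B_0$.

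It remains to compare this space with $Z_{B_0}$. By Theorem 2.1 (a), the latter is a quasi-compact open subset which contains all rank one points. Its preimage in a geometric point $\operatorname{Spa}(C',C'^+)$ is therefore $\operatorname{Spa}(C',C''^+)$ for a larger valuation ring $C''^+$. The map $C'^+/p\to C''^+/p$ is an almost isomorphism. Hence $\mathcal J_M$ has almost the same cohomology on both spaces. ∎

## 3. Eichler–Shimura maps and periods

### 3.1. The Hodge–Tate map on a smooth formal scheme

Let $\mathcal U$ be a smooth rigid space of dimension $d$ over $C$, and let $\nu$ be the projection from its pro-étale to its étale site. We have $R^d\nu_*\widehat{\mathcal O}(d)=\Omega^d$ [S2, Prop. 3.23]. This gives the Hodge–Tate map
$$\mathrm{HT}\colon H^d(\mathcal U,\widehat{\mathcal O}(d))\longrightarrow H^0(\mathcal U,\Omega^d).$$
It commutes with pullbacks and with traces along finite étale maps. It sends the cup product of the Kummer classes of units $u_1,\dots,u_d$ to $d\log u_1\wedge\dots\wedge d\log u_d$ [S2, Lem. 3.24].

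**Lemma 3.1.** *Assume that $\mathcal U$ is the generic fibre of a smooth formal $\mathcal O_C$-scheme $\mathfrak U$. Then $\mathrm{HT}$ maps $H^d(\mathcal U,\widehat{\mathcal O}^+(d))$ into $H^0(\mathfrak U,\Omega^d)$, and it induces almost morphisms*
$$H^d(\mathcal U,\mathcal O^+/p^n(d))\longrightarrow H^0(\mathfrak U,\Omega^d/p^n).$$
*These are linear over $\mathcal O_{\mathfrak U}/p^n$. They commute with pullbacks, and with traces along finite flat maps of smooth formal schemes which are étale on generic fibres.*

*Proof.* Suppose first that $\mathfrak U=\operatorname{Spf}R$ is étale over a torus, and let $R_\infty$ be obtained by extracting all $p$-power roots of the coordinates. Then $H^i(\mathcal U,\widehat{\mathcal O}^+)$ is almost isomorphic to $H^i(\mathbb Z_p^d,R_\infty)$. This group vanishes for $i>d$. For $i=d$ it is the sum of a module killed by $p$ and a free $R$-module, generated by the cup product of the Kummer classes of the coordinates [S1, Lem. 5.5 and 5.6]. An element of $\Omega^d_R[1/p]$ which is multiplied into $\Omega^d_R$ by $\mathfrak m$ lies in $\Omega^d_R$. This proves the first claim.

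Now let $y$ be a class modulo $p^n$ and let $\epsilon\in\mathfrak m$. Since $H^{d+1}$ is almost zero, $\epsilon y$ lifts locally on $\mathfrak U$ to a class with coefficients in $\widehat{\mathcal O}^+(d)$. Two lifts differ by a multiple of $p^n$, so their images under $\mathrm{HT}$ glue modulo $p^n$. The compatibilities can be checked étale locally on such lifts. ∎

The local system of a finite module $M$ becomes constant on a finite étale cover of $\mathfrak I_{B_0}$. Restriction to the generic fibre of $\mathfrak I_{B_0}$, followed by Lemma 3.1, therefore defines an almost morphism
$$\mathrm{ES}_M\colon H^d(M)\otimes\mathcal O_C\longrightarrow H^d_{\text{ét}}(Z_{B_0},j_!(M\otimes\mathcal O^+))\longrightarrow\Omega(M)\otimes\mathcal O_C .$$
It is functorial in $M$ and commutes with the $U_s$ and with the Hecke operators away from $p$. The target has no nonzero element killed by $\mathfrak m$, so it makes sense to ask whether $\mathrm{ES}_M(y)$ is an actual element of it. By (1) we have
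$$\mathrm{ES}_M(\tau y)=[\mu(\chi(\tau))]\,\tau\,\mathrm{ES}_M(y)\qquad(\tau\in G_{\mathbb Q_p}).\tag{4}$$

### 3.2. The congruence relation

**Proposition 3.2.** *For every finite module $M$ we have $\mathrm{ES}_M(H(M))\subset E(M)$.*

*Proof.* The module $M$ is a quotient of a power of some $\Lambda_r$. By Theorem 2.5 (a) and Proposition 1.2, it suffices to treat a class
$$y\in eH^d_c(Y_{K_1(p^r)},\mathbb Z_p(d)).$$
Such a class extends to a smooth compactification, so $\mathrm{HT}(y)$ is a regular $d$-form there, that is, a classical cusp form. Let $f$ be its restriction to the Igusa variety of level $K_1(p^r)\cap P_0$ over $\mathcal O_C$. By Lemma 3.1 the form $f$ is integral. Modulo any $p^n$ it is fixed by powers of $U$ and $U_\mu$, because $y$ is.

Let $\tau\in G_{\mathbb Q_p}$ be any lift of the arithmetic Frobenius, acting on the coefficients $\mathcal O_C$. We claim that
$$g=\tau f-U_\mu f=0.$$
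Fix $n$ and an $\overline{\mathbb F}_p$-point $x$ of the Igusa variety. The sheaf of nearby cycles of $\mathbb Z/p^n(d)$ in degree $d$ is étale locally generated by symbols, by [BK, Thm. 1.4] and the comparison with rigid cohomology groups in [Hu, Thm. 3.5.13]. Since $\overline{\mathbb Q}_p^\times$ is divisible, symbols of integral units suffice. Hence the germ of $f$ at $x$ is congruent modulo $p^n$ to a finite sum of forms
$$\omega=d\log u_1\wedge\dots\wedge d\log u_d,\qquad u_i\in W'[[q_\alpha-1]]^\times .$$
Here $W'$ is the valuation ring of a finite $\tau$-stable extension of $W[1/p]$.

The endomorphism $\phi^*\tau$ lifts the absolute Frobenius. So $\phi^*\tau u_i=u_i^pv_i$, with $v_i$ congruent to $1$ modulo the maximal ideal of $W'$. The series $\log v_i$ has bounded denominators. Therefore
$$\phi^*\tau\omega=p^d\omega+d\beta$$
for a $(d-1)$-form $\beta$ with bounded denominators. Taking the trace along $\phi$, which has degree $p^d$, we obtain
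$$\tau\omega-U_\mu\omega=p^{-d}\,d(\operatorname{tr}_\phi\beta).$$

In Serre–Tate coordinates $\operatorname{tr}_\phi$ is divisible by $p^d$ on functions, and $\phi^*$ multiplies each $d\log q_\alpha$ by $p$. Thus $\operatorname{tr}_\phi$ is divisible by $p$ on $(d-1)$-forms. It follows that for all large $k$ the germ of $U_\mu^kg$ at $\phi^{k+1}(x)$ vanishes modulo $p^n$. We can choose $k$ such that also $\phi^k(x)=x$ and $U_\mu^kg\equiv g\pmod{p^n}$. Then $g$ vanishes modulo $p^n$ at $\phi(x)$. As $x$ and $n$ were arbitrary, $g=0$.

The claim holds for every lift $\tau$, so $f$ is fixed by inertia. By the theorem of Ax–Sen–Tate it is defined over $W$, and then $\sigma f=U_\mu f$. ∎

### 3.3. Lifting ordinary cusp forms

**Proposition 3.3.** *Let $M$ be a finite module killed by $p$. Then $S(M)$ is finite and $\mathrm{ES}_M\colon H(M)\to E(M)$ is surjective.*

*Proof.* Let $f\in S(M)$, and consider the open subgroup
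$$B'=t(B_0\cap L_0)t^{-1}\ltimes N_{P,0}$$
of $B_0$. We have $f=U(U^{a-1}f)$ for some $a\ge1$. By Proposition 1.3 (a), $f$ is therefore the trace of a cuspidal section $f'$ of $M\otimes\Omega^d$ on $\mathfrak I_{B'}$.

The group $B'$ acts on $N_{P,0}/p$ through $T_0$. So the root coordinates modulo $p$ are $1$-cocycles $B'\to\mathbb F_p(\alpha)$ for $\alpha\in\Phi_P$. Their cup product defines a class
$$\kappa\in H^d(Y_{B'},\mathbb F_p(\delta)).$$
By Proposition 1.3 (b), these cocycles are locally on $\mathfrak I$ the Kummer classes of units which agree with the $q_\alpha$ up to $p$-th powers. After adjusting the sign we get $\mathrm{HT}(\kappa)=\omega_{\mathrm{can}}$ modulo $p$.

Write $f'=g\,\omega_{\mathrm{can}}$. By Proposition 1.3 (c), $g$ is a $B'$-invariant function on $\mathfrak I^{\mathrm{tor}}$ modulo $p$, with values in $M(-\delta)$, and it vanishes along $D$. As a section of $M(-\delta)\otimes\mathcal O^+/p$ on the generic fibre, it vanishes on a neighbourhood of $D$. The map from the toroidal compactification to $X_{G_0}$ is proper, so $g$ defines a section of $\mathcal J_{M(-\delta)}$ over $Z_{B'}$. Let
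$$z\in H^d_{\text{ét}}(Z_{B_0},\mathcal J_M)$$
be the corestriction of $g\cup\kappa$. By Lemma 3.1 we have $\mathrm{HT}(z)=f$.

Take $\epsilon\in\mathfrak m$ which is not divisible by $p$. By Theorem 2.5 (b), $\epsilon z$ is the restriction of some $y\in H^d(M)\otimes\mathcal O_C$. Then $\mathrm{ES}_M(y)=\epsilon f$, and since $f$ is fixed by a power of $U$, also
$$\mathrm{ES}_M(ey)=\epsilon f.$$

Let $S'\subset S(M)\otimes\overline{\mathbb F}_p$ be the subspace spanned by $\mathrm{ES}_M(H(M))$. This makes sense by Proposition 3.2, and $S'$ has finite dimension by Proposition 1.2. We have shown that $\epsilon f\in S'\otimes_{\overline{\mathbb F}_p}\mathcal O_C/p$. As $\epsilon$ is nonzero in $\mathcal O_C/p$, this forces $f\in S'$.

Hence $S(M)$ is finite and $S'=S(M)\otimes\overline{\mathbb F}_p$. By Lang's theorem $E(M)$ is an $\mathbb F_p$-form of this space. A subgroup of $E(M)$ which spans it must be all of $E(M)$. ∎

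### 3.4. The $\Lambda$-adic Eichler–Shimura map

We first recall the classical maps. Let $V$ and $\lambda$ be as in §1.2. The top quotient of the Hodge–Tate filtration of $V\otimes\widehat{\mathcal O}$ is $\mathcal E_V\otimes\widehat{\mathcal O}$, where $\mathcal E_V$ is the automorphic vector bundle attached to the $N_P$-coinvariants of $V[1/p]$. Composing with $\mathrm{HT}$ gives
$$\mathrm{HT}_V\colon H^d_c(Y_{K_1(p^r)},V(d))\longrightarrow H^0(Y_{K_1(p^r),C},\mathcal E_V\otimes\Omega^d).$$
This is the projection onto holomorphic cusp forms in Faltings' Hodge–Tate decomposition, see [Fa] and [RC, §4]. As usual, a classical form is viewed as a $p$-adic one by restricting it to the Igusa tower, trivializing $\mathcal E_V$ there, and applying $\mathrm{pr}$.

**Theorem 3.4.** *In Situation 1.1 the following hold.*

(a) *The $\Lambda$-module $\mathbb H$ is finitely generated, and $\mathbb S$ and $\mathbb E$ are finitely generated and projective. For every finitely generated $\Lambda$-module $M$ we have $H(M)=\mathbb H\otimes_\Lambda M$, and likewise for $S$ and $E$. The natural map $\mathbb E\,\widehat\otimes\,W\to\mathbb S\,\widehat\otimes\,W$ is an isomorphism.*

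(b) *The maps $\mathrm{ES}_M$ define a $\Lambda$-linear surjection*
$$\mathrm{ES}\colon\mathbb H\longrightarrow\mathbb E=(\mathbb S\,\widehat\otimes\,W)^{\sigma=U_\mu}.$$
*It commutes with $G_{\mathbb Q_p}$, with all $U_s$, and with the Hecke operators away from $p$.*

(c) *For every $V$ and every $r\ge1$, the map $\mathrm{ES}\otimes_\Lambda\Lambda_r(\lambda)$ is the restriction of $\mathrm{HT}_V$ to $eH^d_c(Y_{K_1(p^r)},V(d))$.*

(d) *$\mathbb E$ is the largest $\Lambda$-torsion free quotient of $\mathbb H$ on which inertia acts through the character $[\mu\circ\chi]$.*

*Proof.* By Proposition 3.3 and left exactness, $S(M)$ is finite for every finite module $M$. Lang's theorem then gives $E(M)\otimes W=S(M)\otimes W$. An exact sequence $0\to M'\to M\to M''\to0$ of finite modules yields a commutative diagram with exact rows
$$\begin{array}{ccccccccc}&&H(M')&\to&H(M)&\to&H(M'')&\to&0\\&&\downarrow&&\downarrow&&\downarrow\\0&\to&E(M')&\to&E(M)&\to&E(M'').\end{array}$$
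By Proposition 3.3 and induction on the length, all vertical maps are surjective. Hence $E$ is exact, and so is $S$. A right exact $\Lambda$-linear functor from finite modules to finite modules is the tensor product with its value at $\Lambda$. This value is finitely generated, and it is projective if the functor is exact. This proves (a). Together with (4), it also proves (b).

On $Y^{\mathrm{can}}$ the map $\pi$ is constant with value $o$. So there the top quotient of the Hodge–Tate filtration is given by the projection of $V$ to its $N_P$-coinvariants. The resulting trivialization of $\mathcal E_V$ is the usual one: for $V=V_p$ it is the Hodge–Tate isomorphism $T_pA^{\text{ét}}\otimes\mathcal O\cong\omega_{A^\vee}$. Since $\mathrm{pr}$ factors through the coinvariants, (c) follows from Proposition 1.2 and the functoriality of $\mathrm{HT}$ in the coefficients.

For (d), note first that the Igusa variety meets every geometric component of $Y_{K_1(p^r)}$. Indeed, the ordinary locus is dense, and $T_0$ permutes transitively the components above a given component of $Y_{G_0}$. So a classical form is determined by its restriction to the Igusa tower.

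Let $\mathbb K$ be the kernel of $\mathrm{ES}$. As $\mathbb E$ is projective, $\mathbb K\otimes_\Lambda\Lambda_1$ is the kernel of $\mathrm{HT}$ on $eH^d_c(Y_{K_1(p)},\mathbb Z_p(d))$. Over $C$ the map $\mathrm{HT}$ is the projection onto the part of Hodge–Tate weight $0$. Hence this weight does not occur in $\mathbb K\otimes_\Lambda\Lambda_1[1/p]$.

Let $\mathbb K'$ be the image of $\mathbb K$ in a quotient as in (d). Inertia acts on $\mathbb K'\otimes_\Lambda\Lambda_1[1/p]$ through a finite group, so this space is zero. Every irreducible component of $\operatorname{Spec}\Lambda$ contains a point of $\operatorname{Spec}\Lambda_1[1/p]$. Therefore $\mathbb K'$ is a torsion module, and hence zero. ∎

The following consequence says that the holomorphic $p$-adic periods of ordinary forms are units.

**Corollary 3.5.** *For every $V$ and $r\ge1$, the image of $eH^d_c(Y_{K_1(p^r)},V(d))$ under $\mathrm{HT}_V$ is a free $\mathbb Z_p$-module. The matrix which expresses a basis of it in terms of a basis of the integral ordinary cusp forms $S(\Lambda_r(\lambda))$ is invertible over $W$.*

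*Proof.* By Theorem 3.4 the image is $E(\Lambda_r(\lambda))$, and its base change to $W$ is $S(\Lambda_r(\lambda))\otimes W$. ∎

### 3.5. Hilbert modular varieties

Let $F$ be a totally real field of degree $d$ in which $p$ splits completely. Let $Y'$ be the Shimura variety for $\operatorname{Res}_{F/\mathbb Q}\mathrm{GL}_2$ of level $K'$. We take a sufficiently small tame level $K_1(\mathfrak n)$, in the model where the cusps at infinity are rational. At $p$ we take any group $K'_p$ between the groups $K'_1(p^r)$ and $K'_0(p^r)$ of matrices which are upper unipotent, respectively upper triangular, modulo $p^r$.

Let $e$ be the projector of $U_p$. Let $S^{\mathrm{ord}}$ be the ordinary part of the module of cusp forms of parallel weight two and level $K'$ with $q$-expansions in $\mathbb Z_p$.

**Corollary 3.6.** *The Hodge–Tate map induces a surjection*
$$eH^d_c(Y',\mathbb Z_p(d))\longrightarrow\mathrm{Gr}^0:=(S^{\mathrm{ord}}\otimes W)^{\sigma=U_p}.$$
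*It factors through interior cohomology, and its kernel has no Hodge–Tate weight $0$. Inertia acts on $\mathrm{Gr}^0$ through the diamond operators $\operatorname{diag}(\chi,1)$. If these act trivially, the comparison isomorphism identifies $S^{\mathrm{ord}}$ with the lattice*
$$(\mathrm{Gr}^0\otimes W)^{G_{\mathbb Q_p}}\subset D_{\mathrm{dR}}(\mathrm{Gr}^0[1/p]).$$

For $d=2$ this is the comparison conjectured in [FJ], with the graded piece taken modulo torsion.

*Proof.* Let $Y''$ be the moduli space of polarized Hilbert–Blumenthal abelian varieties of level $K'$, where the polarization module runs through representatives of the narrow class group. Totally positive units act on the polarizations. This makes $Y''\to Y'$ a finite étale Galois cover, with group $\Delta$ say, which is compatible with $U_p$ [Hi, Ch. 4].

Let $G$ be the subgroup of matrices with rational determinant. At level $K'_0(p^r)$ the moduli space is a finite union of Shimura varieties for $G$. The space $Y''$ is the cover of this union attached to the finite $T_0$-set $K'_0(p^r)/K'_p$. So Theorem 3.4 applies to $Y''$, with $t=\mu(p)=\operatorname{diag}(p,1)$ and $M=\mathbb Z_p[K'_0(p^r)/K'_p]$.

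Let $S''$ be the resulting module of ordinary $p$-adic cusp forms. They are all classical, since the image of $\mathrm{HT}$ spans them. By the $q$-expansion principle $(S'')^\Delta=S^{\mathrm{ord}}$. Pulling back to $Y''$ now shows that the Hodge–Tate map of $Y'$ takes values in $\mathrm{Gr}^0$.

The functor $S\mapsto(S\otimes W)^{\sigma=U_p}$ is exact, and $\mathrm{HT}$ commutes with traces. For surjectivity it is therefore enough to show that the trace of $\Delta$ maps $p$-adic cusp forms onto their invariants. These forms are the sections of a coherent sheaf on the minimal compactification of the Igusa variety, which is affine. So the question is local, and away from the cusps it is clear because the cover is étale.

At a cusp, a cusp form is a series $\sum a_\xi q^\xi$ over totally positive $\xi$ which is invariant under a group of units. The translations in the stabilizer of the cusp in $\Delta$ form a group of order prime to $p$, because $K'_p$ contains all integral upper unipotent matrices. The quotient of the stabilizer by this group acts freely on the unit orbits of exponents. Hence every invariant series is a trace.

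The Hodge–Tate map is defined on $H^d(Y')$, so it factors through interior cohomology. The statements on the kernel and on inertia follow as in Theorem 3.4. The last statement follows from $\mathrm{Gr}^0\otimes W=S^{\mathrm{ord}}\otimes W$ by taking Galois invariants, because the Hodge–Tate comparison is, up to sign, the associated graded of the de Rham comparison [S1]. ∎

**Remark 3.7.**

(a) The projectivity of $\mathbb S$ is due to Hida [Hi]. Our argument does not use it and gives another proof.

(b) Splitness of $G$ enters in Lemma 2.2, where every Weyl element has to be represented in $G_0$. In Lemma 2.3 we need $p\ne2$ to know that $\Gamma$ is torsion free.

(c) For $d>1$ the kernel of $\mathrm{ES}$ is expected to have further graded pieces, described by higher Hida theory (see [Gr] for the Hilbert case). We prove nothing about these. In particular the conjecture in [GLZ] on coherent $H^1$ is not settled here.

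## References

[AIS] F. Andreatta, A. Iovita, G. Stevens, *Overconvergent Eichler–Shimura isomorphisms*, J. Inst. Math. Jussieu 14 (2015).

[BCGP] G. Boxer, F. Calegari, T. Gee, V. Pilloni, *Modularity theorems for abelian surfaces*, arXiv:2502.20645.

[BK] S. Bloch, K. Kato, *$p$-adic étale cohomology*, Publ. Math. IHÉS 63 (1986).

[BP] G. Boxer, V. Pilloni, *Higher Coleman theory*, arXiv:2110.10251.

[BSV] A. Burungale, M. Sangiovanni Vincentelli, *Theta classes on modular curves and Euler systems I: Constructions*, arXiv:2612.00677.

[Ca] B. Cais, *The geometry of Hida families II*, Compos. Math. 154 (2018).

[CGH] A. Caraiani, D. Gulotta, C.-Y. Hsu, C. Johansson, L. Mocz, E. Reinecke, S.-C. Shih, *Shimura varieties at level $\Gamma_1(p^\infty)$ and Galois representations*, Compos. Math. 156 (2020).

[CGJ] A. Caraiani, D. Gulotta, C. Johansson, *Vanishing theorems for Shimura varieties at unipotent level*, arXiv:1910.09214.

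[Di] M. Dimitrov, *Galois representations modulo $p$ and cohomology of Hilbert modular varieties*, Ann. Sci. ÉNS 38 (2005).

[DRW] H. Diao, G. Rosso, J.-F. Wu, *Perfectoid overconvergent Siegel modular forms and the overconvergent Eichler–Shimura morphism*, arXiv:2106.00094.

[Fa] G. Faltings, *Hodge–Tate structures and modular forms*, Math. Ann. 278 (1987).

[FJ] M. Fornea, Z. Jin, *Hirzebruch–Zagier classes and rational elliptic curves over quintic fields*, arXiv:2005.02520.

[GLZ] G. Grossi, D. Loeffler, S. L. Zerbes, *Asai–Flach classes, $p$-adic $L$-functions, and the Bloch–Kato conjecture for $\mathrm{GO}(4)$*, arXiv:2407.17055.

[Gr] G. Grossi, *Higher Hida theory for Hilbert modular varieties in the totally split case*, arXiv:2106.05666.

[Hi] H. Hida, *$p$-adic automorphic forms on Shimura varieties*, Springer, 2004.

[Hu] R. Huber, *Étale cohomology of rigid analytic varieties and adic spaces*, Vieweg, 1996.

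[Ka] N. Katz, *Serre–Tate local moduli*, Lecture Notes in Math. 868, 1981.

[KLZ] G. Kings, D. Loeffler, S. L. Zerbes, *Rankin–Eisenstein classes and explicit reciprocity laws*, Camb. J. Math. 5 (2017).

[Ko] R. Kottwitz, *Points on some Shimura varieties over finite fields*, J. Amer. Math. Soc. 5 (1992).

[La] K.-W. Lan, *Arithmetic compactifications of PEL-type Shimura varieties*, Princeton Univ. Press, 2013.

[MT] A. Mokrane, J. Tilouine, *Cohomology of Siegel varieties with $p$-adic integral coefficients and applications*, Astérisque 280 (2002).

[Oh] M. Ohta, *On the $p$-adic Eichler–Shimura isomorphism for $\Lambda$-adic cusp forms*, J. reine angew. Math. 463 (1995).

[Pa] L. Pan, *On locally analytic vectors of the completed cohomology of modular curves*, Forum Math. Pi 10 (2022).

[RC] J. E. Rodríguez Camargo, *Locally analytic completed cohomology*, arXiv:2209.01057.

[S1] P. Scholze, *$p$-adic Hodge theory for rigid-analytic varieties*, Forum Math. Pi 1 (2013).

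[S2] P. Scholze, *Perfectoid spaces: a survey*, Current Developments in Mathematics 2012.

[S3] P. Scholze, *On torsion in the cohomology of locally symmetric varieties*, Ann. of Math. 182 (2015).

[S4] P. Scholze, *Étale cohomology of diamonds*, arXiv:1709.07343.

[We] T. Wedhorn, *Ordinariness in good reductions of Shimura varieties of PEL-type*, Ann. Sci. ÉNS 32 (1999).
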